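\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,text={150mm,240mm},centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\dd}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Existence and uniqueness of the potential in time-dependent density functional theory for Coulomb systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the time-dependent density of $N$ electrons determines the external potential (the Runge--Gross theorem) without any analyticity assumption. Coulomb repulsion and point nuclei are allowed, and the driving field may be merely measurable in time. The main results concern strictly positive densities on the three-dimensional torus. There the potential depends Lipschitz continuously on the density. Moreover, every sufficiently regular density which matches the initial state is generated by a potential for a short time, and for an arbitrarily long time if it stays close to that of an initial eigenstate. This yields the existence of the time-dependent Kohn--Sham potential. A second result extends uniqueness to $\R^3$, for potentials whose difference is produced by charges in a bounded region. The proofs use a norm adapted to the Schr\"odinger operator, in which the Volterra equation for the potential loses no derivatives.
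\end{abstract}

\section{Introduction}

Time-dependent density functional theory is a standard tool for computing the dynamics of electrons, but the two statements on which it rests have been difficult to justify for Coulomb systems. Consider the Schr\"odinger equation
\be\label{eq:S}
 i\partial_t\psi=H_{v(t)}\psi,\qquad H_v=-\Delta+\sum_{j<k}w(x_j-x_k)+\hat v,\qquad \hat v=\sum_{j=1}^N v(x_j),
\ee
with a given interaction $w$ and initial state $\psi_0$. Let $\rho(t,x)$ be the one-particle density of $\psi$. The two statements are: (a) $\rho$ determines $v$ up to a function of time alone; (b) every reasonable $\rho$ comes from some $v$. Statement (a) makes all observables functionals of the density. Statement (b), applied with $w=0$ to the density of an interacting system, provides the Kohn--Sham potential, which is the object that practical computations approximate.

Both statements concern an equation with memory, because $\rho(t)$ depends on $v$ at all earlier times. When this equation is solved for $v$ by iteration, each step costs a spatial derivative. The classical arguments avoid the iteration by expanding in powers of $t$. Here we remove the loss of derivatives instead.

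\paragraph{Previous results.} Runge and Gross \cite{RG} argued for (a) when the potentials are analytic in time. Van Leeuwen \cite{vL99} gave a formal power series construction for (b). He also treated (a) without power series in linear response around a ground state \cite{vL01}. Cusps of the wave function can destroy Taylor expansions in time \cite{YB}. Fournais, Lampart, Lewin and {\O}stergaard S{\o}rensen \cite{FLLS} made the argument of \cite{RG} rigorous for smooth potentials and states, and showed that high-order expansions are essentially incompatible with the Coulomb interaction.

The inverse problem can also be written as a nonlinear Schr\"odinger equation \cite{MTWB,Tok}. On a finite lattice this is an ordinary differential equation, which leads to local existence and uniqueness \cite{FT}. In the continuum, Ruggenthaler and van Leeuwen \cite{RvL} proposed a fixed point scheme in a time-weighted norm. Its convergence depends on a bound for the response of the internal forces which is assumed rather than proved; see \cite{RPvL,Penz}. We know of no earlier proof of (a) or (b) for the many-body problem in the continuum which covers general non-analytic potentials and point nuclei.

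\paragraph{Goal of the paper.} We prove (a), and a local version of (b), for positive densities on a torus, with Coulomb singularities in both $v$ and $w$.

Our formulation parallels the work of Lienert and N\"oth \cite{LN} on integral equations for two Dirac particles. They also face a Volterra equation which loses derivatives in ordinary Sobolev norms. Their remedy is to measure only the unknown and its images under the operators which the Green's functions invert. A time weight, a device going back to Bielecki \cite{Bie}, then gives a contraction. We measure the difference $\phi$ of two solutions of \eqref{eq:S} by its energy and by $(i\partial_t-H_v)\phi$.

That this norm closes requires an additional observation: when the density is prescribed, the potential is a Lagrange multiplier, and its leading contribution to the energy of $\phi$ vanishes. Cancellations of this kind are familiar from the pressure in incompressible fluids and from Schr\"odinger maps (see e.g.\ \cite{JS}). Indeed, for one spinor particle with constant density our problem is the incompressible Schr\"odinger flow of \cite{Chern}.

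\paragraph{Overview.} Sec.~\ref{sec:setting} fixes the class of solutions and explains the choice of norm. The results are stated in Sec.~\ref{sec:results}, first for the torus and then for $\R^3$. They are proved in Sec.~\ref{sec:proofs}. Sec.~\ref{sec:concl} lists what remains open.

\section{Setting of the problem}\label{sec:setting}

\subsection{Regular solutions and the force equation}

Let $\Omega$ be $\T^3=(\R/2\pi\mathbb Z)^3$ or $\R^3$, and let $\HH^s$ be the antisymmetric subspace of $H^s(\Omega^N,(\mathbb C^2)^{\otimes N})$. We write $\|\cdot\|_s$ for the $H^s$ norm on $\Omega$ or on $\Omega^N$. Inner products are antilinear in the first argument, and a dot denotes $\partial_t$. The interaction $w$ is real, even and $C^1$ away from $0$, with
\be\label{eq:w}
 |w(x)|\le C(1+|x|^{-1}),\qquad |\nabla w(x)|\le C(1+|x|^{-2}).
\ee
This includes $w=0$ and the Coulomb interaction on either space. External potentials are real and lie in $\V=L^2(\Omega)+L^\infty(\Omega)$. Then $H_v$ is self-adjoint on $\HH^2$ \cite{Kato}. Since $\|\hat v\psi\|_0\le C\|v\|_\V\|\psi\|_{7/4}$, and likewise for the interaction, we have
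\be\label{eq:kato}
 \|\psi\|_2\le C(\|H_v\psi\|_0+\|\psi\|_0),\qquad
 \tfrac12\|\psi\|_1^2\le\langle\psi,(H_v+C_0)\psi\rangle\le C\|\psi\|_1^2,
\ee
with constants that are uniform for $v$ in bounded subsets of $\V$. We set
\be
 \dd{\phi}{\psi}(x)=N\re\int \phi(x,x_2,\dots,x_N)^\dagger\,\psi(x,x_2,\dots,x_N)\,dx_2\cdots dx_N,
\ee
also for functions without permutation symmetry. The density of $\psi$ is $\rho=\dd\psi\psi$. For antisymmetric functions, $\re\langle\phi,\hat v\psi\rangle=\int v\,\dd\phi\psi$.

A pair $(\psi,v)$ solving \eqref{eq:S} for almost all $t\in[0,T]$, with $\|\psi\|_0=1$, is called a \emph{regular solution} if:
\begin{enumerate}
\item[(R1)] $\psi\in L^\infty([0,T],\HH^2)$ and $\dot\psi\in L^\infty([0,T],\HH^1)$.
\item[(R2)] $v=a+b$, where $b$ and $\nabla b$ are bounded and measurable on $[0,T]\times\Omega$, the family $a(t)$ is bounded in $\V$, and
\[|\langle\phi,(\hat a(t)-\hat a(t'))\phi\rangle|\le C|t-t'|\,\|\phi\|_1^2\qquad\text{for all }\phi\in\HH^1.\]
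\end{enumerate}
By interpolation $\psi\in C([0,T],\HH^{7/4})$. Hence $\rho$ is bounded in $H^2$ and continuous in $H^{7/4}$ (Lemma~\ref{lem:prod}); in particular it is continuous in $(t,x)$. For bounded measurable $c(t)$, the pair $(e^{-iN\int_0^tc}\psi,\,v+c)$ is again a regular solution with the same density.

A normalized $\psi_0\in\HH^2$ is \emph{admissible} if $H_{v_*}\psi_0\in\HH^1$ for some $v_*\in\V$. Every normalized eigenfunction of an operator $H_{v_*}$ is admissible. The next lemma shows that regular solutions are plentiful, also when $v_*$ describes point nuclei.

\begin{lemma}\label{lem:supply}
Let $\psi_0$ be admissible, with potential $v_*$. Let $b(t,x)$ be real and measurable, with spatial derivatives of order $0,\dots,3$ bounded on $[0,T]\times\Omega$. Then the solution of \eqref{eq:S} with $v=v_*+b$ and $\psi(0)=\psi_0$ is regular.
\end{lemma}

The density and the potential are linked by the force equation, which also underlies \cite{vL99,RvL}. Put $L_\sigma u=\dv(\sigma\nabla u)$ and define the symmetric real-bilinear map
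\be
 Q(\phi,\psi)=4\sum_{k,l=1}^3\partial_k\partial_l\dd{\partial_{x_1^k}\phi}{\partial_{x_1^l}\psi}
 +2(N-1)\dv\dd{\phi}{\nabla w(x_1-x_2)\psi}.
\ee

\begin{lemma}\label{lem:force}
A regular solution satisfies $\dot\rho=2\dd{\psi}{i\Delta\psi}$ and, in the sense of distributions,
\be\label{eq:force}
 \ddot\rho+\Delta^2\rho=2L_\rho v+Q(\psi,\psi).
\ee
\end{lemma}

Both lemmas are proved in Sec.~\ref{sec:prooflemmas}.

\subsection{Choice of norm}

Given two regular solutions $(\psi_j,v_j)$ with densities $\rho_j$, we write
\be\label{eq:diff}
 \phi=\psi_1-\psi_2,\quad u=v_1-v_2,\quad \delta=\rho_1-\rho_2,\quad
 \psi=\tfrac12(\psi_1+\psi_2),\quad v=\tfrac12(v_1+v_2).
\ee
With $D=i\partial_t-H_{v(t)}$, Eqs.~\eqref{eq:S} and \eqref{eq:force} give
\begin{align}
 D\phi&=\hat u\psi,\qquad\qquad 2\dd\phi\psi=\delta,\label{eq:D}\\
 2L_{\rho_1}u&=\ddot\delta+\Delta^2\delta-2L_\delta v_2-2Q(\phi,\psi).\label{eq:Lu}
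\end{align}

\paragraph{The loss of derivatives.} Suppose that $\delta=0$, that $\phi(0)=0$, and that all coefficients are smooth. Inverting $D$ by Duhamel's formula and inserting the result into \eqref{eq:Lu} gives a Volterra equation for $u$. The direct estimates are
\[
 \|\phi(t)\|_s\le C\int_0^t\|u(t')\|_s\,dt',\qquad \|u(t)\|_s\le C\|\phi(t)\|_{s+1}.
\]
One derivative is lost, whatever $s$ and the time weight are. With Coulomb singularities, large $s$ is not available in the first place.

\paragraph{A norm adapted to the equation.} In analogy with \cite{LN}, we keep track of $\phi$ and $D\phi$ only. By \eqref{eq:D}, the latter is determined by $u$. We set
\be\label{eq:norm}
 [\phi,u]^2(t)=\|\phi(t)\|_1^2+\|u(t)\|_{-1/2}^2,\qquad
 \|(\phi,u)\|_g^2=\esssup_{0\le t\le T}\frac{[\phi,u]^2(t)}{g(t)^2},
\ee
with $g(t)=e^{\lambda t}$. We never differentiate $D\phi$ in space. The energy of $\phi$ changes through the term $\re\langle\dot\phi,D\phi\rangle=\int u\dd{\dot\phi}{\psi}$, and the second equation in \eqref{eq:D} moves the time derivative onto $\psi$, which is known to be regular. The exponent $-1/2$ is dictated by two requirements: $\dd{\phi}{\dot\psi}$ lies in $H^{1/2}$, and $Q(\phi,\psi)$ lies in $H^{-5/2}$.

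\section{Results}\label{sec:results}

\subsection{Results for the torus}

Let $\Omega=\T^3$. We measure the difference of two densities by
\[
 d(t)=\|\delta(t)\|_{3/2}+\|\dot\delta(t)\|_{1/2}+\|\ddot\delta(t)\|_{-5/2},
\]
which is essentially bounded for regular solutions. The central estimate is of Volterra type and has the same norm on both sides.

\begin{lemma}\label{lem:core}
Consider two regular solutions with $\rho_1>0$ on $[0,T]\times\T^3$ and $\int u(t,x)\,dx=0$. Then, for almost all $t$,
\be\label{eq:core}
 [\phi,u]^2(t)\le C\Big(\|\phi(0)\|_1^2+d(t)^2+\int_0^t\big([\phi,u]^2+d^2\big)\,dt'\Big).
\ee
The constant depends only on $N$, $w$, $\min\rho_1$ and the bounds in (R1) and (R2).
\end{lemma}

\begin{theorem}[Uniqueness and stability of the potential]\label{thm:unique}
Under the assumptions of Lemma~\ref{lem:core},
\be\label{eq:stab}
 \esssup_{t}\big(\|\psi_1-\psi_2\|_1+\|v_1-v_2\|_{-1/2}\big)\le C_T\Big(\|\psi_1(0)-\psi_2(0)\|_1+\esssup_t d(t)\Big).
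\ee
In particular, if any two regular solutions have the same initial state and the same strictly positive density on $[0,T]$, then $v_1-v_2$ is a function of time alone.
\end{theorem}

The proofs are in Sec.~\ref{sec:proofunique}. The same mechanism, applied to $\dot\psi$ in place of $\phi$, gives existence.

\begin{theorem}[Existence of the potential]\label{thm:exist}
Let $\rho\in C^3([0,T_0],H^{9/4}(\T^3))$ be strictly positive, with $\int\rho(t,x)\,dx=N$. Let $\psi_0$ be admissible, with
\be\label{eq:match}
 \dd{\psi_0}{\psi_0}=\rho(0),\qquad 2\dd{\psi_0}{i\Delta\psi_0}=\dot\rho(0).
\ee
\begin{enumerate}
\item[(a)] For some $T>0$ there is a unique regular solution on $[0,T]$ with initial state $\psi_0$, density $\rho$ and $\int v(t,x)\,dx=0$. It satisfies $v\in L^\infty([0,T],H^{1/4})$ and $\dot v\in L^\infty([0,T],H^{-1/2})$.
\item[(b)] Either this solution extends to $[0,T_0]$, or it extends to an interval $[0,T^*)$ on which $\|\psi\|_2+\|\dot\psi\|_1$ is unbounded.
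\item[(c)] If $\psi_0$ is an eigenfunction of some $H_{v_*}$, there is $\varepsilon=\varepsilon(\psi_0,T_0)>0$ such that the solution exists on $[0,T_0]$ whenever $\ddot\rho(0)=0$ and $\|\rho-\rho(0)\|_{C^3([0,T_0],H^{9/4})}\le\varepsilon$.
\end{enumerate}
\end{theorem}

This is proved in Sec.~\ref{sec:proofexist}. Its assumptions are met by the densities of Coulomb systems under smoothly switched fields, which leads to the following result (Sec.~\ref{sec:proofKS}).

\begin{theorem}[Existence of the Kohn--Sham potential]\label{thm:KS}
Let $w$ satisfy \eqref{eq:w}, let $v_*\in H^{1/4}(\T^3)$, and let $\psi_0$ be a normalized eigenfunction of $H_{v_*}$ with strictly positive density. Let $b\in C^\infty(\R\times\T^3)$ be real and vanish for $t\le0$. Let $\rho$ be the density of the solution with potential $v_*+b$ and initial state $\psi_0$.
\begin{enumerate}
\item[(a)] There is a Slater determinant $\Phi_0$ which is admissible for $w=0$ and satisfies \eqref{eq:match}. For each such $\Phi_0$ there are $T>0$ and a regular solution $(\Phi,v_{\rm KS})$ of the non-interacting equation on $[0,T]$ with initial state $\Phi_0$ and density $\rho$. The potential $v_{\rm KS}$ is unique up to a function of time, and each $\Phi(t)$ is a Slater determinant.
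\item[(b)] Suppose that $\Phi_0$ is also an eigenfunction of a non-interacting Hamiltonian. Then any given $T$ can be reached if $b$ is replaced by $\epsilon b$ with $\epsilon$ small enough.
\end{enumerate}
\end{theorem}

\paragraph{Remarks.}
\begin{enumerate}
\item \emph{Point nuclei.} The periodic Coulomb potential has Fourier coefficients proportional to $|k|^{-2}$, so it lies in $H^s$ for all $s<1/2$. Thus Thm.~\ref{thm:KS} covers point nuclei together with Coulomb repulsion.
\item \emph{Time dependence.} By Lemma~\ref{lem:supply}, Thm.~\ref{thm:unique} applies to driving fields which are only bounded and measurable in time. No smallness of the fields or of $T$ is needed.
\item \emph{The conditions on $\psi_0$ are necessary.} For a regular solution, $H_{a(t)}\psi(t)=i\dot\psi-\hat b\psi$ is essentially bounded in $\HH^1$ and continuous in $\HH^{-1}$. Hence $\psi(t)$ is admissible for every $t$. Eq.~\eqref{eq:match} follows from Lemma~\ref{lem:force} and the weak continuity of $\psi$ in $\HH^2$.
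\end{enumerate}

\subsection{Results for the whole space}

On $\R^3$ the density decays, so $L_\rho$ degenerates at infinity. This does no harm if the unknown part of the potential is generated by charges in a bounded region.

\begin{theorem}[Uniqueness on $\R^3$]\label{thm:R3}
Let two regular solutions on $[0,T]$, with $\Omega=\R^3$, have the same initial state and the same density $\rho$. Suppose that $v_1(t)-v_2(t)$ is harmonic in $\{|x|>R\}$ for almost all $t$, and that $\rho>0$ on $[0,T]\times\{|x|\le R\}$. Then $v_1-v_2$ is a function of time alone.
\end{theorem}

The proof is in Sec.~\ref{sec:proofR3}. Compactly supported differences are a special case.

\section{Proofs}\label{sec:proofs}

\subsection{Product estimates}

We use the multiplication theorem for Sobolev spaces in three dimensions \cite[Thm.~8.3.1]{Hor}. It states that
\be\label{eq:mult}
 \|fh\|_s\le C\|f\|_{s_1}\|h\|_{s_2}\quad\text{if}\quad s_1+s_2\ge0,\quad s\le\min(s_1,s_2),\quad s\le s_1+s_2-\tfrac32,
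\ee
where the last inequality must be strict if $s_1$, $s_2$ or $-s$ equals $3/2$. It carries over to $\T^3$ by a partition of unity. It also holds for the pointwise inner product of Hilbert space valued functions, as one sees by replacing each Fourier transform by its pointwise norm.

\begin{lemma}\label{lem:prod}
The following estimates hold:
\begin{align}
 \|\dd\phi\psi\|_{1/2}&\le C\|\phi\|_1\|\psi\|_1,\qquad |\langle\phi,\hat u\psi\rangle|\le C\|u\|_{-1/2}\|\phi\|_1\|\psi\|_1,\label{eq:p1}\\
 \|\dd\phi\psi\|_s&\le C\|\phi\|_s\|\psi\|_{\max(s,7/4)}\qquad(0\le s\le2),\label{eq:p2}\\
 \|L_\sigma u\|_{s-2}&\le C\|\sigma\|_{7/4}\|u\|_s\qquad(-\tfrac12\le s\le\tfrac52),\label{eq:p3}\\
 \|L_\sigma u\|_{-5/2}&\le C\min\big(\|\sigma\|_1\|u\|_{1/4},\ \|\sigma\|_{3/2}\|u\|_0\big),\label{eq:p4}\\
 \|Q(\phi,\psi)\|_{s-7/2}&\le C\|\phi\|_s\|\psi\|_2\qquad(1\le s\le2).\label{eq:p5}
\end{align}
\end{lemma}

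\begin{proof}
Regard $\phi$ and $\psi$ as functions of $x_1$ with values in $L^2$ of the other variables. The first estimate in \eqref{eq:p1} and Eqs.~\eqref{eq:p2}--\eqref{eq:p4} are then cases of \eqref{eq:mult}. The second estimate in \eqref{eq:p1} follows by duality, applied to $\phi$ and to $i\phi$.

The first term of $Q$ is controlled by $H^{s-1}\cdot H^1\subset H^{s-3/2}$. For the second, put $\omega=1+|x_1-x_2|^{-1}$ and take a vector field $h\in L^3(\Omega)$. Hardy's inequality in $x_2$, followed by H\"older's inequality and $H^1\subset L^6$ in $x_1$, gives
\[
 \Big|\int h\cdot\dd{\phi}{\nabla w(x_1-x_2)\psi}\Big|\le C\|\omega\phi\|_0\,\|\omega\, h(x_1)\psi\|_0\le C\|\phi\|_1\|h\|_{L^3}\|\psi\|_2 .
\]
Since $H^{1/2}\subset L^3$, the second term of $Q$ is bounded in $H^{-3/2}$ by $C\|\phi\|_1\|\psi\|_2$.
\end{proof}

\subsection{Proof of Lemmas \ref{lem:supply} and \ref{lem:force}}\label{sec:prooflemmas}

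For a real function $f$ on $\Omega$, let
\[
 A_f=[\Delta,\hat f]=\sum_j\big(2\nabla f(x_j)\cdot\nabla_j+\Delta f(x_j)\big).
\]
This operator is skew-symmetric.

\begin{proof}[Proof of Lemma \ref{lem:supply}]
By \eqref{eq:kato}, the space
\[
 \DD(v_*)=\{\psi\in\HH^2:H_{v_*}\psi\in\HH^1\}
\]
is the domain of $(H_{v_*}+C_0)^{3/2}$. So $e^{-itH_{v_*}}$ acts on it as a bounded, strongly continuous group. We have $H_{v_*}\hat b\psi=\hat bH_{v_*}\psi-A_b\psi$, and $A_b$ maps $\HH^2$ to $\HH^1$. Thus $\hat b(t)$ is uniformly bounded on $\DD(v_*)$, and the Dyson series converges in $C([0,T],\DD(v_*))$. This gives (R1), and (R2) holds with $a=v_*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:force}]
The formula for $\dot\rho=2\dd\psi{\dot\psi}$ holds because real multiplication operators drop out of $\dd{\psi}{-iH_v\psi}$. For $f\in C_c^\infty(\Omega)$ it says that $\int f\dot\rho=\langle\psi,-iA_f\psi\rangle$. By (R1) this is Lipschitz in $t$, with derivative $2\re\langle H_v\psi,A_f\psi\rangle$. It remains to show that, for $\psi\in\HH^2$ and $v\in\V$,
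\be\label{eq:virial}
 2\re\langle H_v\psi,A_f\psi\rangle=\int f\,\big(2L_\rho v+Q(\psi,\psi)-\Delta^2\rho\big).
\ee
Both sides are continuous on $\HH^2$, so we may take $\psi$ smooth and compactly supported. Integration by parts gives
\[
 2\re\langle-\Delta\psi,A_f\psi\rangle=4\sum_{k,l}\int\partial_k\partial_lf\,\dd{\partial_{x_1^k}\psi}{\partial_{x_1^l}\psi}-\int\rho\,\Delta^2f .
\]
Moreover, $\re(\psi^\dagger A_f\psi)=\sum_j\dv_j\big(|\psi|^2\nabla f(x_j)\big)$. Hence $\hat v$ contributes $2\int v\dv(\rho\nabla f)$, and the interaction contributes $-2(N-1)\int\nabla f\cdot\dd{\psi}{\nabla w(x_1-x_2)\psi}$. The sum of these terms is \eqref{eq:virial}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:core} and Theorem \ref{thm:unique}}\label{sec:proofunique}

We first invert $L_\rho$, in a form that also serves for the approximations in Sec.~\ref{sec:proofexist}. Let $P_n$ be the projection onto the Fourier modes $0<|k|\le n$ on $\T^3$, and let $X_n$ be the space of real functions in its range.

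\begin{lemma}\label{lem:ell}
Let $\rho\ge c>0$, $\|\rho\|_2\le1/c$ and $-\frac12\le s\le\frac52$. There are $C,\epsilon_0>0$, depending only on $c$ and $s$, such that
\be\label{eq:ell}
 \|u\|_s\le C\|P_nL_\sigma u\|_{s-2}
\ee
for all $n$, all $u\in X_n$ and all real $\sigma$ with $\|\sigma-\rho\|_{7/4}\le\epsilon_0$. Moreover, $L_\rho$ is an isomorphism between the mean-zero subspaces of $H^s$ and $H^{s-2}$, and its inverse has norm at most $C$.
\end{lemma}

\begin{proof}
By \eqref{eq:p3} it suffices to treat $\sigma=\rho$. For $s=1$, test $L_\rho u$ with $u$.

For $1<s\le\frac52$, put $\Lambda=(1-\Delta)^{(s-1)/2}$ and test with $\Lambda^2u\in X_n$. This gives
\[
 \|P_nL_\rho u\|_{s-2}\|u\|_s\ge\langle\Lambda(\rho\nabla u),\Lambda\nabla u\rangle\ge c\|\nabla u\|_{s-1}^2-\|[\Lambda,\rho]\nabla u\|_0\|\nabla u\|_{s-1}.
\]
Given $\epsilon>0$, write $\rho=\rho'+\rho''$, where $\|\rho''\|_{7/4}\le\epsilon$ and $\rho'$ is a Fourier truncation whose degree depends only on $\epsilon$ and $c$. By \eqref{eq:mult}, $\|[\Lambda,\rho'']\nabla u\|_0\le C\epsilon\|u\|_s$. As $\rho'$ is smooth, $\|[\Lambda,\rho']\nabla u\|_0\le C_\epsilon\|u\|_{s-1}$. For small $\epsilon$ we obtain
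\[
 \|u\|_s\le C\big(\|P_nL_\rho u\|_{s-2}+\|u\|_{s-1}\big).
\]
Now use $\|u\|_{s-1}\le\epsilon'\|u\|_s+C_{\epsilon'}\|u\|_1$ and the case $s=1$ to get \eqref{eq:ell}.

The operator $P_nL_\rho$ is symmetric and invertible on $X_n$. By duality, the bound for its inverse at the index $s$ implies the bound at the index $2-s$. This covers $-\frac12\le s<1$.

Finally, apply \eqref{eq:ell} to $P_nu$ and let $n\to\infty$. This gives $\|u\|_s\le C\|L_\rho u\|_{s-2}$ for all $u\in H^s$ of mean zero. If $h\in H^{s-2}$ has mean zero, any weak limit point of $(P_nL_\rho)^{-1}P_nh$ solves $L_\rho u=h$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:core}]
Apply Lemma~\ref{lem:ell} with $s=-\frac12$ to \eqref{eq:Lu}. With \eqref{eq:p4} and \eqref{eq:p5} we find
\be\label{eq:ubound}
 \|u(t)\|_{-1/2}\le C\big(\|\phi(t)\|_1+d(t)\big).
\ee
Decompose the mean potential as $v=a+b$ according to (R2). After moving a constant from $b$ to $a$, the quantity $e(t)=\langle\phi,H_{a(t)}\phi\rangle$ is comparable to $\|\phi\|_1^2$, by \eqref{eq:kato}. By (R1) and (R2), $e$ is Lipschitz, and almost everywhere
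\[
 \dot e\le C\|\phi\|_1^2+2\re\langle\dot\phi,H_a\phi\rangle .
\]
According to \eqref{eq:D}, $H_a\phi=i\dot\phi-\hat b\phi-\hat u\psi$. Since $\re\langle\dot\phi,i\dot\phi\rangle=0$, we obtain
\be\label{eq:edot}
 \dot e\le C\|\phi\|_1^2-2\re\langle\dot\phi,\hat b\phi\rangle-2\int u\,\dd{\dot\phi}{\psi}.
\ee
In the second term we insert $\dot\phi=-i(H_v\phi+\hat u\psi)$. Real multiplication operators drop out of $\im\langle H_v\phi,\hat b\phi\rangle$, so \eqref{eq:p1} gives
\[
 |\re\langle\dot\phi,\hat b\phi\rangle|\le|\langle\nabla\phi,(\nabla\hat b)\phi\rangle|+|\langle\hat u\psi,\hat b\phi\rangle|\le C[\phi,u]^2 .
\]
For the third term, differentiate the constraint $2\dd\phi\psi=\delta$ in time:
\be\label{eq:cancel}
 -2\int u\,\dd{\dot\phi}{\psi}=2\int u\,\dd{\phi}{\dot\psi}-\int u\,\dot\delta
 \le C\|u\|_{-1/2}\big(\|\phi\|_1\|\dot\psi\|_1+d\big).
\ee
Thus $\dot e\le C([\phi,u]^2+d^2)$. Integrating and adding the square of \eqref{eq:ubound} proves \eqref{eq:core}.
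\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
The weight satisfies $g(t)^{-2}\int_0^tg^2\le1/(2\lambda)$. Let $\lambda$ be the constant in \eqref{eq:core}. Dividing \eqref{eq:core} by $g(t)^2$ yields
\[
 \|(\phi,u)\|_g^2\le\tfrac12\|(\phi,u)\|_g^2+C'\big(\|\phi(0)\|_1^2+\esssup d^2\big).
\]
The left side is finite, so \eqref{eq:stab} follows. For the last statement, first add the spatial mean of $v_1-v_2$ to $v_2$ and adjust the phase of $\psi_2$. This changes neither the initial state nor the density.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}}\label{sec:proofexist}

Uniqueness follows from Thm.~\ref{thm:unique}. For existence, put
\[
 \rho_0=\rho(0),\qquad q=\ddot\rho+\Delta^2\rho\in C^1([0,T_0],H^{-7/4}),\qquad r=\|\rho-\rho_0\|_{C^3([0,T_0],H^{9/4})}.
\]

\paragraph{Step 1: The initial potential.} By \eqref{eq:p5} and Lemma~\ref{lem:ell}, there is a unique $v_0\in H^{1/4}$ of mean zero with
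\be\label{eq:v0}
 2L_{\rho_0}v_0=q(0)-Q(\psi_0,\psi_0).
\ee
We claim that $\psi_0\in\DD(v_0)$. Let $\xi=H_{v_*}\psi_0\in\HH^1$. An integration by parts gives
\[
 \re\langle\xi,A_f\psi_0\rangle=\int\nabla f\cdot G,\qquad G=\dd{\xi}{\nabla_1\psi_0}-\dd{\nabla_1\xi}{\psi_0},
\]
and $G\in L^2$ by \eqref{eq:p1} and \eqref{eq:p2}. Comparing \eqref{eq:virial} for $v_*$ with \eqref{eq:v0}, we get
\be\label{eq:v0v}
 2L_{\rho_0}(v_0-v_*)=\ddot\rho(0)+2\dv G\in H^{-1}.
\ee
Lemma~\ref{lem:ell}, used with $s=1$ and $s=0$, shows that $v_0-v_*\in H^1$. Multiplication by an $H^1$ function of one particle coordinate maps $H^2(\Omega^N)$ to $H^1(\Omega^N)$, by the embeddings $H^2\subset L^\infty$ and $H^1\subset L^6$ in that coordinate. Hence $H_{v_0}\psi_0\in\HH^1$, as claimed.

In case (c) we have $G=0$ and $\ddot\rho(0)=0$, so $v_0-v_*$ is constant. In that case we add a constant to $v_0$ to arrange $H_{v_0}\psi_0=0$. The constant is removed at the end by a change of phase.

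\paragraph{Step 2: Finitely many constraints.} Fix $n$. We look for $v=v_0+y$ with $y(t)\in X_n$, and for $\psi$ with density $\sigma=\dd\psi\psi$, such that
\be\label{eq:gal}
 i\dot\psi=H_v\psi,\qquad\psi(0)=\psi_0,\qquad 2P_nL_\sigma v=P_n\big(q-Q(\psi,\psi)\big).
\ee
Where $\sigma>0$, the operator $P_nL_\sigma$ is invertible on $X_n$. The last equation then defines $y$ as a function of $(t,\psi)$ which is continuous, and locally Lipschitz in $\psi\in\DD(v_0)$. As in the proof of Lemma~\ref{lem:supply}, $\hat y$ is bounded on $\DD(v_0)$. Picard iteration in Duhamel's formula therefore gives a local solution
\[
 \psi\in C(\DD(v_0))\cap C^1(\HH^1).
\]
It continues as long as $\|\psi\|_2+\|H_{v_0}\psi\|_1$ stays bounded and $\sigma$ stays bounded away from $0$. By \eqref{eq:v0}, $y(0)=0$. By \eqref{eq:p2}, \eqref{eq:p4} and \eqref{eq:p5}, $y$ is $C^1$ in time, and
\be\label{eq:ydot}
 2P_nL_\sigma\dot y=P_n\big(\dot q-2Q(\dot\psi,\psi)-2L_{\dot\sigma}v\big).
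\ee
Now compare \eqref{eq:gal} with the force equation for $\sigma$. Since $P_n$ commutes with $\Delta$, the function $z=P_n(\sigma-\rho)$ solves $\ddot z+\Delta^2z=0$. Its initial data vanish by \eqref{eq:match}. Thus
\be\label{eq:constraint}
 P_n\sigma(t)=P_n\rho(t).
\ee

\paragraph{Step 3: The energy identity.} The function $\chi=\dot\psi$ lies in $C(\HH^1)\cap C^1(\HH^{-1})$ and solves $i\dot\chi=H_v\chi+F$, where $F=\widehat{\dot y}\,\psi\in C(\HH^1)$. We claim that
\be\label{eq:en1}
 \frac{d}{dt}\langle\chi,H_v\chi\rangle=\int\dot y\,\dd\chi\chi-2\re\langle\dot\chi,F\rangle .
\ee
To justify this, let $\chi_h$ and $y_h$ be the forward difference quotients in time of $\psi$ and $y$. Then $\chi_h\in C^1(\HH^1)\cap C(\HH^2)$ solves the same equation with $F_h=\hat y_h\psi(\cdot+h)$ in place of $F$. For $\chi_h$ and $F_h$, the identity \eqref{eq:en1} is a direct computation. As $h\to0$, we have $\chi_h\to\chi$ and $F_h\to F$ in $C(\HH^1)$, and $\dot\chi_h\to\dot\chi$ in $C(\HH^{-1})$. So the integrated identity passes to the limit.

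For each fixed $f\in X_n$, differentiating \eqref{eq:constraint} twice gives
\[
 2\re\langle\dot\chi,\hat f\psi\rangle+2\int f\,\dd\chi\chi=\int f\ddot\rho .
\]
At time $t$ we use this with $f=\dot y(t)$. It eliminates $\dot\chi$ from \eqref{eq:en1}, just as \eqref{eq:cancel} eliminated $\dot\phi$. Choose $C_0$ such that \eqref{eq:kato} holds for all potentials of $L^2$ norm at most $\|v_0\|_0+1$. Then $E=\langle\chi,(H_v+C_0)\chi\rangle$ satisfies
\be\label{eq:en2}
 \dot E=\int\dot y\,\big(3\dd\chi\chi-\ddot\rho\big)+2C_0\im\langle\chi,F\rangle .
\ee
The initial value $E_0=E(0)$ does not depend on $n$, because $\chi(0)=-iH_{v_0}\psi_0$.

\paragraph{Step 4: Bounds independent of $n$.} In this step, $C$ and $C_1$ depend only on $N$, $w$, $\min\rho_0$, $\|\rho_0\|_2$ and $\|v_0\|_{1/4}$. Let $M\ge1$ and $\eta>0$. Suppose that on an interval $[0,T']$
\be\label{eq:boot}
 \|\psi\|_2\le M,\qquad\|\psi-\psi_0\|_1\le\eta,\qquad\|q-q(0)\|_{-7/4}\le\eta,\qquad E\le E_0+1.
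\ee
Interpolation gives $\|\psi-\psi_0\|_{7/4}\le2M\eta^{1/4}$, and so $\|\sigma-\rho_0\|_{7/4}\le CM^2\eta^{1/4}$. If $\eta$ is small in terms of $M$, then $\sigma\ge\frac12\min\rho_0$, and \eqref{eq:ell} applies with $\rho_0$ as the reference density.

Subtracting \eqref{eq:v0} from the last equation in \eqref{eq:gal} yields
\[
 2P_nL_\sigma y=P_n\big(q-q(0)-Q(\psi-\psi_0,\psi+\psi_0)-2L_{\sigma-\rho_0}v_0\big).
\]
By \eqref{eq:p3}, by \eqref{eq:p5} with $s=\frac74$, and by \eqref{eq:ell} with $s=\frac14$, we obtain
\be\label{eq:ybound}
 \|y\|_{1/4}\le C(\eta+M^2\eta^{1/4})\le1
\ee
for small $\eta=\eta(M)$, which we now fix. Consequently \eqref{eq:kato} gives
\be\label{eq:recover}
 \|\chi\|_1^2\le2E,\qquad\|\psi\|_2\le C_1(1+\sqrt E),\qquad\|\psi(t)-\psi_0\|_1\le\int_0^t\sqrt{2E}.
\ee
We also have $\|q(t)-q(0)\|_{-7/4}\le Crt$.

Next, $\|\dot\sigma\|_1\le CM\|\chi\|_1$ by \eqref{eq:p2}. Apply \eqref{eq:ell} with $s=-\frac12$ to \eqref{eq:ydot}, and use \eqref{eq:p4} and \eqref{eq:p5}. This gives
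\be\label{eq:ydotbound}
 \|\dot y\|_{-1/2}\le C\big(r+M\sqrt E\big).
\ee
Inserting this into \eqref{eq:en2} and using \eqref{eq:p1}, we arrive at
\be\label{eq:Ebound}
 |\dot E|\le C\big(r+M\sqrt E\big)\big(r+M\sqrt E+E\big).
\ee

We choose $M=1+C_1(1+\sqrt{E_0+1})$. Then all inequalities in \eqref{eq:boot} are strict at $t=0$. Under \eqref{eq:boot}, the right side of \eqref{eq:Ebound} is bounded independently of $n$. By \eqref{eq:recover} there is therefore a time $T>0$, independent of $n$, such that \eqref{eq:boot} on $[0,T']$ with $T'\le T$ implies the same inequalities in strict form. For fixed $n$, these bounds also control $\|H_{v_0}\psi\|_1=\|i\chi-\hat y\psi\|_1$. By continuity and the continuation criterion of Step~2, the solution of \eqref{eq:gal} exists and satisfies \eqref{eq:boot} on $[0,T]$.

In case (c) we have $E_0=0$. Under \eqref{eq:boot}, Eq.~\eqref{eq:Ebound} then gives $\dot E\le C'(E+r^2)$, and hence $E(t)\le r^2e^{C't}$. If $r$ is small enough, the inequalities \eqref{eq:boot} are again reproduced in strict form, now on all of $[0,T_0]$. So we can take $T=T_0$.

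\paragraph{Step 5: The limit.} Denote the solutions of \eqref{eq:gal} by $(\psi_n,y_n)$. The $\psi_n$ are bounded in $L^\infty(\HH^2)$ and uniformly Lipschitz in $\HH^1$. By \eqref{eq:ybound} and \eqref{eq:ydotbound}, the $y_n$ are bounded in $L^\infty(H^{1/4})$ and uniformly Lipschitz in $H^{-1/2}$. By the Rellich and Arzel\`a--Ascoli theorems, a subsequence converges in $C([0,T],\HH^{7/4}\times L^2)$. The limit $(\psi,y)$ obeys the same bounds.

Since $\hat y_n\psi_n\to\hat y\psi$ in $C([0,T],\HH^0)$, the limit solves \eqref{eq:S} with $v=v_0+y$. It satisfies (R1), and it satisfies (R2) with $a=v$, by \eqref{eq:p1}. By \eqref{eq:constraint}, its density has the same nonzero Fourier modes as $\rho$. Both have integral $N$, so they are equal. This proves (a) and (c).

For (b), note that $\|v_0\|_{1/4}\le C(1+\|\psi_0\|_2^2)$ by \eqref{eq:v0}. So $T$ depends only on $\rho$ and on a bound for $\|\psi_0\|_2+\|H_{v_0}\psi_0\|_1$, and it is uniform in the starting time. Along our solution, all terms of \eqref{eq:force} are continuous in $H^{-5/2}$. Thus $v(t_1)$ is the solution of \eqref{eq:v0} for any starting time $t_1$. By weak continuity, $\psi(t_1)$ satisfies \eqref{eq:match} at $t_1$, and
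\[
 \|\psi(t_1)\|_2+\|H_{v(t_1)}\psi(t_1)\|_1\le\esssup\|\psi\|_2+\esssup\|\dot\psi\|_1 .
\]
As long as the right side stays bounded, we can restart with steps of a fixed length. The potentials agree at the junctions, so the concatenated solution is regular. This proves (b). \qed

\subsection{Proof of Theorem \ref{thm:KS}}\label{sec:proofKS}

\paragraph{Regularity of the density.} Add a constant to $v_*$ so that $H_{v_*}\psi_0=0$. Then $\zeta=\psi-\psi_0$ vanishes for $t\le0$ and solves
\[
 \zeta(t)=-i\int_0^\infty e^{-isH_{v_*}}\,\hat b(t-s)\big(\psi_0+\zeta(t-s)\big)\,ds .
\]
Consider the $C^5$ maps $(-\infty,T_0]\to\HH^2$ which vanish for $t\le0$, with the norm $\sum_{k\le5}\sup_te^{-\lambda t}\|\partial_t^k\zeta\|_2$. Time derivatives commute with the convolution, and both $e^{-isH_{v_*}}$ and the time derivatives of $\hat b$ are bounded on $\HH^2$. So the linear part of the right side has norm $O(1/\lambda)$ on this space. Choosing $\lambda$ large, we get $\psi\in C^5([0,T_0],\HH^2)$, and hence $\rho\in C^5([0,T_0],H^2)$. By \eqref{eq:force}, \eqref{eq:p3} and \eqref{eq:p5},
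\[
 \Delta^2\rho=2L_\rho(v_*+b)+Q(\psi,\psi)-\ddot\rho\in C^3([0,T_0],H^{-7/4}).
\]
Thus $\rho\in C^3([0,T_0],H^{9/4})$, with $\dot\rho(0)=\ddot\rho(0)=0$. The density is positive for a short time. If $b$ is replaced by $\epsilon b$, the same argument shows that $\rho-\rho(0)=O(\epsilon)$ in this space.

\paragraph{An admissible Slater determinant.} We use the equidensity orbitals of Harriman \cite{Har}, with an additional common phase. Let $\rho_0=\rho(0)$ and $\nu=\sqrt{\rho_0/N}\in H^{9/4}$. Define
\[
 \Theta(x^1)=2\pi\int_0^{x^1}\!\!\int_{\T^2}\nu(s,x^2,x^3)^2\,dx^2dx^3\,ds,
\]
so that $\Theta(x^1+2\pi)=\Theta(x^1)+2\pi$ and $\Theta'\in H^{9/4}$. By Lemma~\ref{lem:ell}, there is a real $S\in H^{5/2}$ with
\be\label{eq:phase}
 -2L_{\rho_0}S=\dot\rho(0)+(N+1)\,\partial_1(\rho_0\Theta').
\ee
The right side lies in $H^1$, and so does $\nabla\rho_0\cdot\nabla S$, by \eqref{eq:mult}. Hence $\Delta S\in H^1$, that is, $S\in H^3$.

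Put $f_k=e^{i(k\Theta+S)}\in H^3$ and $\varphi_k=\nu f_k$ for $k=1,\dots,N$, all with the same spin. The substitution $x^1\mapsto\Theta$ shows that the $\varphi_k$ are orthonormal. Their Slater determinant $\Phi_0\in\HH^2$ has density $\rho_0$, and \eqref{eq:phase} is the second condition in \eqref{eq:match}. Finally, with $\tilde v=\Delta\nu/\nu\in L^2$,
\[
 (-\Delta+\tilde v)\varphi_k=-\nu\Delta f_k-2\nabla\nu\cdot\nabla f_k\in H^1 .
\]
So $\Phi_0$ is admissible for $w=0$.

\paragraph{Conclusion.} Apply Thm.~\ref{thm:exist}(a) and (c) with $w=0$. In the approximations \eqref{eq:gal} the Hamiltonian is then a one-body operator, so each $\psi_n(t)$ is a Slater determinant. This property means that the one-particle density matrix is a projection, and it is therefore preserved in the limit. \qed

\subsection{Proof of Theorem \ref{thm:R3}}\label{sec:proofR3}

We keep the notation \eqref{eq:diff}; now $\delta=0$. By the mean value property, $u(t)$ is bounded on $\{|x|\ge R+1\}$, uniformly in $t$. Being harmonic there, it has a limit $c(t)$ at infinity. After adding $c(t)$ to $v_2$, we may assume that $u(t)$ lies in the space $\mathcal U$ of functions in $\V$ which are harmonic for $|x|>R$ and tend to $0$ at infinity.

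By continuity, $\rho>0$ on $[0,T]\times\{|x|\le R_2\}$ for some $R_2>R$. Fix a smooth cutoff $\theta$ which is supported in $\{|x|<R_2\}$ and equals $1$ near $\{|x|\le R\}$. Set
\[
 \|u\|_*=\|\theta u\|_{-1/2}+\|(1-\theta)u\|_{L^\infty}.
\]
The second estimate in \eqref{eq:p1} remains true with $\|u\|_*$ in place of $\|u\|_{-1/2}$. We claim that
\be\label{eq:ellR3}
 \|u\|_*\le C\|L_{\rho(t)}u\|_{-5/2}\qquad\text{for all }u\in\mathcal U,\ t\in[0,T].
\ee
Given this, \eqref{eq:Lu} and \eqref{eq:p5} yield $\|u\|_*\le C\|\phi\|_1$. The arguments of Sec.~\ref{sec:proofunique} from \eqref{eq:edot} on then apply with $\|u\|_*$ and $d=0$, and show that $\phi=0$ and $u=0$.

Suppose that \eqref{eq:ellR3} fails. Then there are $t_k\to t$ and $u_k\in\mathcal U$ with $\|u_k\|_*=1$ and $L_{\rho(t_k)}u_k\to0$ in $H^{-5/2}$. On $\{|x|>R\}$ the $u_k$ are harmonic and bounded as distributions, so a subsequence converges there in $C^\infty_{\rm loc}$. By the maximum principle and interior estimates, $u_k$ and $\nabla u_k$ converge uniformly on $\{|x|\ge R'\}$ for every $R'>R$.

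Write $\rho=\rho(t)$. Since $\rho(t_k)\to\rho$ in $H^{7/4}$, we also have $L_\rho u_k\to0$ in $H^{-5/2}$. Here we use \eqref{eq:p3} for $\theta u_k$, and the uniform gradient bound for $(1-\theta)u_k$. Now
\be\label{eq:loc}
 L_\rho(\theta u_k)=\theta L_\rho u_k+\rho\nabla\theta\cdot\nabla u_k+\dv(\rho u_k\nabla\theta),
\ee
and the last two terms converge in $L^2$. Place the ball $\{|x|\le R_2\}$ in a larger torus, and extend $\rho$ from a neighborhood of the support of $\theta$ to a positive $H^2$ function on it. Lemma~\ref{lem:ell} holds on a torus of any size. It shows that $\theta u_k$ minus its mean converges in $H^{-1/2}$. The means converge too, because all $\theta u_k$ vanish on a fixed open set.

We thus obtain a limit $u$ with $\|u\|_*=1$ and $L_\rho u=0$, which is harmonic for $|x|>R$ and vanishes at infinity. By \eqref{eq:loc}, $L_\rho(\theta u)\in L^2$, so $\theta u\in H^2$ by Lemma~\ref{lem:ell}. Test $L_\rho u=0$ with $\theta(x/\ell)u(x)$ and let $\ell\to\infty$. Since $\rho\in L^1$, and $u$ and $\nabla u$ are bounded near infinity, this gives $\int\rho|\nabla u|^2=0$. So $u$ is constant on $\{|x|<R_2\}$, and by analyticity it equals the same constant for $|x|>R$. As it vanishes at infinity, $u=0$. This contradicts $\|u\|_*=1$. \qed

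\section{Conclusion and outlook}\label{sec:concl}

For strictly positive densities on the torus, the inverse problem of time-dependent density functional theory has a unique and stable solution, which exists at least for a short time. Only $\psi\in\HH^2$ and $\dot\psi\in\HH^1$ are used. This lies below the regularity at which Coulomb cusps become an obstacle, and it is the reason why the same proof covers point nuclei and electron repulsion.

The following questions are not settled here.
\begin{itemize}
\item \emph{Zeros and decay of the density.} Positivity enters through Lemma~\ref{lem:ell}. On $\R^3$ we prove uniqueness only for potentials whose difference is harmonic outside a ball, and we prove no existence statement. In particular, Thm.~\ref{thm:R3} does not contain the results of \cite{FLLS} for smooth, time-analytic potentials. A general theorem would need weighted estimates for $L_\rho$ together with control of the tails of $\psi$.
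\item \emph{Long times for strong fields.} We do not know whether the second alternative in Thm.~\ref{thm:exist}(b) occurs. If it does, the Kohn--Sham potential could cease to exist in our class while the interacting density stays regular and positive.
\item \emph{Sudden switching.} Thm.~\ref{thm:unique} allows discontinuous driving fields, but Thm.~\ref{thm:exist} asks for more time regularity of $\rho$ than a general regular solution provides. Closing this gap would extend Thm.~\ref{thm:KS} to such fields.
\end{itemize}

\end{document}
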